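\documentclass[11pt,letterpaper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}{Condition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\intt}{int}
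\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rmax}{max}

\title[CONTRACTIBLE 4-MANIFOLDS BELOW EUCLIDEAN GROWTH]
{Contractible 4-Manifolds\\ with Nonnegative Ricci Curvature\\ below Euclidean Volume Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a contractible complete Riemannian 4-manifold with
nonnegative Ricci curvature is homeomorphic to $\R^4$ whenever the
volume of its balls grows at least like $r^\alpha$ for some
$\alpha>(24+4\sqrt6)/15=2.253\ldots$. An and Yoon proved this for
$\alpha=4$. The geometric construction gives an exhaustion by
compact domains whose boundaries admit positive scalar curvature,
each domain arising from the preceding one by attaching handles of
index at most two. A topological criterion shows that a contractible
4-manifold with such an exhaustion is simply connected at infinity.
The criterion assumes nothing about the fundamental groups of the
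exteriors. Its proof combines a surgery construction with Daemi's
theorem on homology cobordisms of the Poincar\'e sphere.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

A contractible open 4-manifold is homeomorphic to $\R^4$ exactly when
it is simply connected at infinity \cite{Freedman}, and the interiors
of Mazur manifolds show that this property can fail. In dimension
three, nonnegative Ricci curvature excludes the analogous examples
\cite{SY,Liu}. In dimension four, Semola conjectured that it does so
for metrics of Euclidean volume growth \cite[Conjecture~5.8]{Semola},
and An and Yoon recently proved his conjecture
\cite[Theorem~1.1]{AY}. Euclidean growth is the fastest growth that
volume comparison permits. We show that the conclusion persists far
below this rate. Put
\[
 \delta_0=\frac{2}{3+2\sqrt6},\qquad
 \alpha_0=2+\delta_0=\frac{24+4\sqrt6}{15}=2.253\ldots.
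\]

\begin{condition}[Geometric hypotheses]\label{cond:geometry}
Let $(M,g)$ be a connected oriented complete smooth Riemannian
4-manifold without boundary, with $\Ric_g\ge0$. Fix $p\in M$ and set
\[
 V(r)=\Vol_gB_r(p),\qquad \Phi(r)=\int_r^\infty\frac{t\,dt}{V(t)}.
\]
Assume that $\Phi$ is finite and that, for some $\delta>\delta_0$,
\begin{equation}\label{eq:hyp}
 \liminf_{r\to\infty}r^\delta\Phi(r)=0.
\end{equation}
\end{condition}

If $V(r)\ge cr^\alpha$ for large $r$, with $c>0$ and
$\alpha>\alpha_0$, then $\Phi(r)\le Cr^{2-\alpha}$, and
\eqref{eq:hyp} holds for $\delta_0<\delta<\alpha-2$. This includes
cubic growth, which is the growth of the Taub--NUT metric and of
the product of a cigar with a plane.

\begin{theorem}\label{thm:main}
A contractible manifold satisfying Condition~\ref{cond:geometry} is
homeomorphic to $\R^4$. In particular, this holds for every
contractible complete 4-manifold with $\Ric\ge0$ and
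$\liminf_{r\to\infty}V(r)/r^\alpha>0$ for some $\alpha>\alpha_0$.
\end{theorem}

It is a consequence of the following description of the end.

\begin{theorem}[Cofinal simply connected complements]\label{thm:cofinal}
Let $M$ be contractible and satisfy Condition~\ref{cond:geometry}.
Every compact subset of $M$ lies in the interior of a connected
compact regular domain $K$ such that $M\setminus K$ is simply
connected and $\partial K$ is $S^3$ or a connected sum of copies
of $S^1\times S^2$.
\end{theorem}

One would like to have Theorem~\ref{thm:main} with no volume
hypothesis at all. We do not prove that statement, and we do not
determine the smooth structure of $M$. Section~\ref{sec:conclusion}
explains where the method stops.

Chodosh, M\'aximo, and Mukherjee \cite[Theorem~1.2]{CMM} obtained a
recognition theorem for interiors of compact contractible
4-manifolds with uniformly positive scalar curvature. Without a
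growth hypothesis, Cucinotta, Magnabosco, and Semola \cite{CMS}
restrict the ends of manifolds with $\Ric\ge0$ by means of simplicial
volume, and Ozuch \cite{Ozuch} excludes Ricci-flat metrics on
uncountably many exotic $\R^4$'s. The closest earlier work is
\cite{AY}. We follow its plan, which is to find cuts whose boundaries
admit positive scalar curvature (PSC) and whose exteriors have no
handles of index above two. That paper uses Euclidean growth to
construct a metric of uniformly positive scalar curvature, to show
that a Busemann function is proper, and, through \cite{CMS}, to show
that the exterior fundamental groups are finite. None of these three
steps is used here. The last one cannot hold for general manifolds
in our range, as $\R^3\times S^1$ shows.

Our geometric result, Theorem~\ref{thm:exhaustion}, does not require
contractibility. Its cuts are outermost weighted $\mu$-bubbles
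\cite{Gromov,CL}, with a weight and a forcing term built from one
superharmonic function. We apply their stability inequality twice.
One application gives PSC, by the rearrangement of the Gauss equation
used in \cite{SY,Liu}. The other confines the cuts to a compact set,
and it works in the range of exponents familiar from spectral Ricci
bounds \cite{AX,ALS}. To pass from outermost cuts to handles, we
localize the hull capture argument of
\cite[Section~5.4 and Appendix~C]{AY}.

Our topological result is Theorem~\ref{thm:topology}. The criterion
in \cite[Section~6]{AY} assumes that the exterior group contains no
nonabelian free subgroup and that the boundary group surjects onto
the group of the cut. Ours uses a cofinal family of cuts and makes
neither assumption. We remove Poincar\'e sphere summands from the
boundaries with a theorem of Daemi \cite{Daemi}, which extends work
of Taubes \cite{Taubes}. Taubes's theorem has a similar role in
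\cite{CMM}.

Section~\ref{sec:preliminaries} fixes notation.
Sections~\ref{sec:analytic}--\ref{sec:handles} contain the geometric
construction, Section~\ref{sec:topology} the topological criterion,
and Section~\ref{sec:assembly} the proofs of the two theorems above.
The longer proofs are given in the appendices.

\section{Preliminaries}\label{sec:preliminaries}

Homology has integer coefficients. The letters $c,C$ denote positive
constants that may change from line to line.

\subsection{Domains and mean curvature}

A \emph{compact regular domain} $K\subset M$ is a compact
codimension-zero submanifold with nonempty smooth boundary $Y_K$.
It need not be connected. A 3-manifold \emph{admits PSC} if each of
its components carries some metric of positive scalar curvature.

Mean curvature is the divergence of the outward unit normal $\nu$,
and $f_\nu$ denotes a normal derivative. For a smooth weight $w=e^f$,
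we set $H_w=H_g+f_\nu$. In the metric $q=w^{2/3}g$, the area of a
hypersurface $Z$ and its mean curvature are
\begin{equation}\label{eq:conformal}
 \Area_q(Z)=\int_Zw\,dA_g,\qquad H_q=w^{-1/3}H_w.
\end{equation}

\subsection{Three-convexity and handles}

\begin{definition}[Handle bands]\label{def:band}
For compact regular domains $K\subset\intt K'$, write $K\prec K'$ if
$K'\setminus\intt K$ is obtained from a collar of $Y_K$ by attaching
finitely many handles of indices $0,1,2$. This relation is transitive.
\end{definition}

A smooth function is \emph{three-convex} at $x$, for a given metric,
if its Hessian has positive trace on every three-plane in $T_xM$.
We use three elementary facts.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1}
A nondegenerate critical point of a three-convex function has index
at most two.
\item\label{T2}
If $d\phi\ne0$ and $\Hess\phi$ has positive trace on $\ker d\phi$
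throughout a compact set, then $e^{L\phi}$ is three-convex there for
large $L$. Indeed, the trace of $\Hess\phi$ is positive on planes
close to $\ker d\phi$, and $L\,d\phi\otimes d\phi$ dominates on the
others.
\item\label{T3}
For $a>0$, choose a smooth convex function $\vartheta_a$ equal to
$|\cdot|$ outside $(-a,a)$, and put
$\rmax_a(s,t)=\frac12(s+t+\vartheta_a(s-t))$. Then
$\max\le\rmax_a\le\max+a$, with $\rmax_a(s,t)=\max(s,t)$ when
$|s-t|\ge a$. The Hessian of $\rmax_a(v_1,v_2)$ is at least a convex
combination of $\Hess v_1$ and $\Hess v_2$. Hence this function is
three-convex at $x$ if each $v_i$ with
$v_i(x)>\max(v_1,v_2)(x)-a$ is three-convex at $x$.
\end{enumerate}

\subsection{Volume comparison}

Under Condition~\ref{cond:geometry}, put $\rho=1+d_g(p,\cdot)$.
Bishop--Gromov comparison gives $V(2r)\le16V(r)$ and $V(r)\le Cr^4$.
A change of variable, and integration over $[r,2r]$, then give
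\begin{equation}\label{eq:Phi}
 \Phi(2r)\le\Phi(r)\le4\Phi(2r),\qquad
 \Phi(r)\ge\frac{cr^2}{V(r)}\ge\frac{c}{r^2}.
\end{equation}
Thus $V$ and $\Phi$ take comparable values at comparable radii.
The manifold $M$ has exactly one end. It is noncompact because $\Phi$
is finite, and a second end would force linear volume growth by the
splitting theorem \cite{CG}.

\section{Heat potential and forcing functions}\label{sec:analytic}

We assume Condition~\ref{cond:geometry} in
Sections~\ref{sec:analytic}--\ref{sec:handles}.
As $\gamma\uparrow3/2$, the number $\gamma+2\sqrt\gamma$ tends to
$1/\delta_0$. We may therefore fix $\gamma$, $m$, $\varepsilon$ with
\begin{equation}\label{eq:parameters}
 1<\gamma<\tfrac32,\qquad m=\gamma+2\sqrt\gamma,\qquad
 m\delta=1+2\varepsilon,\qquad\varepsilon>0.
\end{equation}
We also put
\[
 \beta=\frac m\gamma=1+\frac2{\sqrt\gamma},\qquad
 C_*=\frac{(\beta+1/3)^2}{4(1/\gamma-2/3)}>0.
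\]
The volume may grow irregularly, so some estimates are made only
along a sequence of radii.

\begin{lemma}[Good radii]\label{lem:good}
There are radii $R_i\to\infty$ such that
\[
 R_i^\delta\Phi(R_i)\to0,\qquad V(R_i)\Phi(R_i)\le R_i^2/\delta.
\]
\end{lemma}

\begin{proposition}[Heat potential]\label{prop:potential}
There is a smooth positive function $u$ on $M$ such that
\begin{equation}\label{eq:potential}
 c\Phi(\rho)\le u\le C\Phi(\rho),\qquad
 |\nabla u|\le\frac{Cu}{\rho},\qquad
 -\Delta u\ge\frac{c}{\rho^{2\varepsilon}V(\rho)}.
\end{equation}
\end{proposition}

From now on,
\[
 w=u^\gamma,\qquad f=\log w,\qquad q=w^{2/3}g,\qquad
 \sigma=-\gamma\frac{\Delta u}{u}.
\]
Gradients, Laplacians, and measures refer to $g$ unless we say
otherwise. We have
\begin{equation}\label{eq:weight}
 -\Delta f=\sigma+\frac{|\nabla f|^2}{\gamma},\qquad
 |\nabla f|\le\frac C\rho,\qquad
 \sigma\ge\frac{c}{\rho^{2\varepsilon}V(\rho)\Phi(\rho)}.
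\end{equation}
By \eqref{eq:Phi}, $w^{1/3}\ge c\rho^{-2\gamma/3}\ge c/\rho$, so $q$
is complete. The same estimate shows that, for $R\ge1$,
\begin{equation}\label{eq:areagrowth}
 \Phi(R)^\gamma\,\frac{V(R)}R\ge cR\,\Phi(R)^{\gamma-1}
 \ge cR^{3-2\gamma},
\end{equation}
and the right side tends to infinity.

\begin{definition}[Admissible forcing]\label{def:forcing}
A function $h=\lambda u^m$, with $\lambda$ smooth and positive,
is \emph{admissible} if
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} $u^m|\nabla\lambda|\le\sigma/2$ on $M$;
\item\label{F2} $C_*h^2\le\sigma/4$ and $h\le1/\rho$ outside a
compact set;
\item\label{F3} $\int_Mhw<\infty$.
\end{enumerate}
\end{definition}

\begin{proposition}[Large admissible forcing]\label{prop:forcing}
For every compact $Q\subset M$ and every $N>0$, some admissible
function $h$ satisfies $h\ge N$ on $Q$.
\end{proposition}

The function $\lambda$ is a large constant near $Q$ and is cut off
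at a good radius. The cutoff is affordable because $u^m$ is much
smaller than $1/\rho$ there.

\section{Outermost PSC cuts}\label{sec:cuts}

\subsection{Barriers}

The manifold may collapse at infinity, so we must prevent minimizers
from extending far out with small area. The following lower bound
does this.

\begin{lemma}[Area at a given scale]\label{lem:area}
Let $Z\subset M$ be a smooth hypersurface, closed as a subset, with
$|H_g|\le\Lambda/\rho$. If $z\in Z$ and $R=d_g(p,z)\ge1$, then
\[
 \Area_g\bigl(Z\cap B_{R/2}(z)\bigr)\ge c(\Lambda)\frac{V(R)}R.
\]
\end{lemma}

\begin{proposition}[Compact barriers]\label{prop:barrier}
Let $h$ be admissible. Every compact subset of $M$ lies in the
interior of a compact regular domain $B$ with $H_w(Y_B)>h$.
\end{proposition}

\subsection{Outermost domains and stability}

We use the following result of Eichmair
\cite[Theorems~1.1, 1.2, and~5.1]{Eichmair}, for the initial data
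tensor $(k/3)q$. The same specialization appears in
\cite[Section~5.2]{AY}. The boundary is smooth by elliptic regularity.

\begin{theorem}[Eichmair]\label{input:eichmair}
Let $(M,q)$ be a complete oriented Riemannian 4-manifold and $k$ a
smooth positive function. Let $A\subset\intt B$ be compact regular
domains with $H_q(Y_A)\le k$ and $H_q(Y_B)>k$. There is a compact
regular domain $T$ with $A\subset T\subset\intt B$ and $H_q(Y_T)=k$
that has the following properties.
\begin{enumerate}
\item It contains every compact regular domain $L$ with
$A\subset L\subset\intt B$ and $H_q(Y_L)\le k$.
\item The $q$-area of $Y_T$ is at most that of the boundary of any
domain between $T$ and $B$.
\end{enumerate}
\end{theorem}

A closed two-sided hypersurface with $H_w=h$ is \emph{stable} if the
linearization of $H_w-h$ under normal variations has nonnegative
first eigenvalue.

\begin{proposition}[Two stability inequalities]\label{prop:stability}
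Let $h$ be admissible, and let $Z$ be a closed connected stable
hypersurface with $H_w=h$. Then
\begin{equation}\label{eq:psc}
 \int_Z\bigl(2|\nabla^Z\psi|^2+\Scal_Z\psi^2\bigr)
 \ge\frac12\int_Z\sigma\psi^2
 \qquad\text{for all }\psi\in C^\infty(Z),
\end{equation}
and
\begin{equation}\label{eq:confine}
 \int_Zu^{-m}\bigl(\sigma-2C_*h^2\bigr)\le0.
\end{equation}
In particular, $Z$ admits PSC.
\end{proposition}

\begin{remark}
These inequalities determine $\alpha_0$. The proof of \eqref{eq:psc}
needs $m\le\gamma+2\sqrt\gamma$, and the proof of \eqref{eq:confine}
needs $\gamma<3/2$. When $V(r)$ is comparable to $r^\alpha$,
Proposition~\ref{prop:forcing} needs $m(\alpha-2)>1$.
\end{remark}

\subsection{Cuts that are outermost in the whole manifold}

\begin{definition}[Outermost cuts]\label{def:cut}
A compact regular domain $K$ is an \emph{outermost cut} if there is
a smooth positive function $k$ on $M$ such that
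\begin{enumerate}[label=(O\arabic*)]
\item\label{O1} $H_q(Y_K)=k$;
\item\label{O2} $K$ is the only compact regular domain $L\supset K$
with $H_q(Y_L)\le k$;
\item\label{O3} every compact set lies in the interior of a compact
regular domain $B$ with $H_q(Y_B)>k$.
\end{enumerate}
\end{definition}

The domain in Theorem~\ref{input:eichmair} could grow without bound
as the barrier $B$ grows. We exclude this by combining
\eqref{eq:confine} with Lemma~\ref{lem:area} at a good radius.

\begin{theorem}[PSC cuts]\label{thm:cuts}
Every compact subset of $M$ lies in the interior of an outermost cut
whose boundary admits PSC.
\end{theorem}

\section{Handles between cuts}\label{sec:handles}

\begin{proposition}[Bands outside an outermost cut]\label{prop:band}
Let $K$ be an outermost cut, and let $K'$ be a compact regular domain
with $K\subset\intt K'$ and $H_q(Y_{K'})>0$. Then $K\prec K'$.
\end{proposition}

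The proof constructs a three-convex Morse function on the band, using
a hull in the sense of Harvey and Lawson \cite{HL}. The hull is
captured as in \cite{AY}, but our test functions live only on $K'$
and have to be three-convex only where they are nonnegative.
Consequently, no global three-convex exhaustion is needed.

\begin{theorem}[PSC exhaustion with handle bands]\label{thm:exhaustion}
Under Condition~\ref{cond:geometry}, $M$ is the union of compact
regular domains $K_1\prec K_2\prec\cdots$ whose boundaries admit PSC.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:cuts}, we can choose outermost cuts with PSC
boundaries such that $K_j\cup\overline{B_j(p)}\subset\intt K_{j+1}$.
All their boundaries have $H_q>0$, so Proposition~\ref{prop:band}
applies to each consecutive pair.
\end{proof}

\section{From handle bands to a simply connected exterior}
\label{sec:topology}

No metric on $M$ is used in this section.

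\begin{condition}[Topological hypotheses]\label{cond:topology}
The smooth 4-manifold $M$ is contractible and is the union of compact
regular domains $K_1\prec K_2\prec\cdots$ whose boundaries admit PSC.
\end{condition}

\subsection{Homology of the cuts}

Let $P$ be the Poincar\'e homology sphere.

\begin{lemma}[Normalized exhaustion]\label{lem:normal}
The domains in Condition~\ref{cond:topology} can be chosen so that,
for every $j$, the following hold.
\begin{enumerate}
\item Both $K_j$ and $Y_{K_j}$ are connected, and
$\pi_1(K_j)\to\pi_1(K_{j+1})$ is trivial.
\item $H_2(K_j)=H_3(K_j)=0$, the group $H_1(K_j)$ is free abelian,
and $H_1(Y_{K_j})\to H_1(K_j)$ is an isomorphism.
\item $Y_{K_j}$ is a connected sum of copies of $P$, $-P$, and
$S^1\times S^2$. The empty sum is $S^3$.
\end{enumerate}
\end{lemma}

\subsection{Excluding Poincar\'e summands}

The next statement is the case $Y=Y'=P$ of
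\cite[Theorem~3 and Corollary~1]{Daemi}. Those results apply because
Daemi's invariant $\Gamma_P$ is nontrivial.

\begin{theorem}[Daemi]\label{input:daemi}
Let $X$ be a compact oriented smooth 4-manifold with
$\partial X=P\sqcup-P$ that is an integral homology cobordism between
its boundary components. Then each of the two components induces a
nontrivial homomorphism to $\pi_1(X)$.
\end{theorem}

\begin{proposition}[The free boundary group]\label{prop:free}
For the exhaustion of Lemma~\ref{lem:normal}, no $Y_{K_j}$ has a
summand $\pm P$. Hence each $Y_{K_j}$ is a connected sum of copies of
$S^1\times S^2$, and its fundamental group is free.
\end{proposition}

If such a summand exists, we double $K_j$ along the rest of its
boundary. We then impose the relations coming from the next handle
band by surgeries in the interior of the double. The result is a
homology cobordism from $P$ to itself in which one boundary group
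dies. Surgeries on relator loops are also used to describe doubles of
ribbon cobordisms in \cite{DLVW}.

\subsection{From the boundary group to the exterior}

\begin{theorem}[A criterion for simply connected exteriors]
\label{thm:topology}
Under Condition~\ref{cond:topology}, every compact subset of $M$ lies
in the interior of a connected compact regular domain whose boundary
is a connected sum of copies of $S^1\times S^2$ and whose complement
is simply connected.
\end{theorem}

\begin{proof}
Take the exhaustion of Lemma~\ref{lem:normal}, and write
\[
 K=K_j,\quad K'=K_{j+1},\quad W=K'\setminus\intt K,\quad
 E=M\setminus\intt K.
\]
Since $Y_K$, $K'$, and $M$ are connected, so are $W$ and $E$.

The group $\pi_1(Y_{K'})$ is free by Proposition~\ref{prop:free}.
Its map to $\pi_1(K')$ is an isomorphism on first homology, and
$H_2(\pi_1(K'))$ is a quotient of $H_2(K')=0$. Stallings's theorem
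\cite[Theorem~3.4]{Stallings} says that a homomorphism which is
bijective on $H_1$ and onto on $H_2$ induces isomorphisms on the
quotients by all finite terms of the lower central series. Free
groups are residually nilpotent, so $\pi_1(Y_{K'})\to\pi_1(K')$ is
injective.

Read from $Y_{K'}$, the band $W$ has only handles of index at least
two. Hence $\pi_1(Y_{K'})\to\pi_1(W)$ is onto, and it follows that
$\pi_1(W)\to\pi_1(K')$ is injective. The map
$\pi_1(Y_K)\to\pi_1(K')$ factors through $\pi_1(K)$ and is trivial.
Therefore $\pi_1(Y_K)$ maps trivially to $\pi_1(W)$, and also to
$\pi_1(E)$.

The trivial map on $\pi_1(K)$ and the identity on $\pi_1(E)$ now
define a surjection
\[
 1=\pi_1(M)=\pi_1(K)*_{\pi_1(Y_K)}\pi_1(E)\longrightarrow\pi_1(E).
\]
Thus $E$ and its interior $M\setminus K$ are simply connected.
This holds for every $j$.
\end{proof}

\section{Cofinality and recognition}\label{sec:assembly}

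\begin{proof}[Proof of Theorem~\ref{thm:cofinal}]
By Theorem~\ref{thm:exhaustion}, $M$ satisfies
Condition~\ref{cond:topology}. Apply Theorem~\ref{thm:topology}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:cofinal}, $M$ has a cofinal family of simply
connected neighborhoods of infinity. A contractible open 4-manifold
that is simply connected at infinity is homeomorphic to $\R^4$
\cite[Corollary~1.2]{Freedman}. For the second assertion, a
contractible manifold is orientable, and the growth bound implies
\eqref{eq:hyp}.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

Volume growth enters the argument only through
Theorem~\ref{thm:exhaustion}. Any other construction of such an
exhaustion gives topological recognition by
Theorem~\ref{thm:topology}, with no further information about
fundamental groups.

Theorem~\ref{thm:exhaustion} is false for quadratic growth. In the
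flat manifold $\R^2\times T^2$, every large compact regular domain has
a boundary component that maps to $T^3$ with nonzero degree, and such
a component does not admit PSC \cite[Proposition~2.2]{CMM}. The
optimal threshold for that theorem therefore lies between $2$ and
$\alpha_0$, and we do not know its value. A proof of
Theorem~\ref{thm:main} along these lines with no growth hypothesis
would have to use contractibility already in the construction of the
cuts. That statement, and the question whether $M$ is diffeomorphic
to $\R^4$, are left open here.

\appendix

\section{Proofs of Section~\ref{sec:analytic}}\label{app:analytic}

\subsection{Proof of Lemma~\ref{lem:good}}

Choose $T_i\to\infty$ with $T_i^\delta\Phi(T_i)\to0$, and let $R_i$
minimize the positive $C^1$ function $r^\delta\Phi(r)$ on $[1,T_i]$.
The minimum values tend to zero, so $R_i\to\infty$. Once $R_i>1$, the
derivative at $R_i$ is nonpositive. This means that
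$\delta\Phi(R_i)\le R_i^2/V(R_i)$. \qed

\subsection{Proof of Proposition~\ref{prop:potential}}

Let $\Theta_t$ be the heat kernel with pole $p$, and put
$r=d_g(p,\cdot)$. The estimates of Li and Yau
\cite[Corollary~3.1 and Theorem~4.1]{LY} and of Souplet and Zhang
\cite{SZ} give
\[
 \frac{c\,e^{-r^2/(3t)}}{V(\sqrt t)}\le\Theta_t\le
 \frac{C\,e^{-r^2/(5t)}}{V(\sqrt t)},\qquad
 |\nabla\Theta_t|\le\frac C{\sqrt t}\Bigl(1+\frac{r^2}t\Bigr)\Theta_t.
\]
Define
\[
 u=\int_1^\infty(1-t^{-\varepsilon})\,\Theta_t\,dt.
\]
We have $\int_{s^2}^\infty V(\sqrt t)^{-1}dt=2\Phi(s)<\infty$. On a
compact set and for $t\ge1$, interior parabolic estimates bound each
spatial derivative of $\Theta_t$ by a multiple of $V(\sqrt t)^{-1}$.
Hence $u$ is smooth and can be differentiated under the integral.

For $1\le t\le\rho^2$, we have
$V(\sqrt t)^{-1}\le(\rho^2/t)^2V(\rho)^{-1}$ and
$e^{-r^2/(5t)}\le Ce^{-\rho^2/(10t)}$. Therefore
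$\Theta_t+\rho|\nabla\Theta_t|\le C/V(\rho)$ in this range.
For $t\ge\rho^2$,
\[
 \frac c{V(\sqrt t)}\le\Theta_t,\qquad
 \Theta_t+\rho|\nabla\Theta_t|\le\frac C{V(\sqrt t)}.
\]
Integrating and using \eqref{eq:Phi}, we obtain
\[
 u+\rho|\nabla u|\le\frac{C\rho^2}{V(\rho)}+C\Phi(\rho)\le C\Phi(\rho).
\]
Integration over $t\ge2\rho^2$ gives $u\ge c\Phi(\rho)$. Finally,
$\Delta\Theta_t=\partial_t\Theta_t$, and $\Theta_t\to0$ as
$t\to\infty$. Integration by parts yields
\[
 -\Delta u=\varepsilon\int_1^\infty t^{-1-\varepsilon}\Theta_t\,dt
 \ge\varepsilon\int_{\rho^2}^{2\rho^2}t^{-1-\varepsilon}\Theta_t\,dt
 \ge\frac c{\rho^{2\varepsilon}V(\rho)}.
\]
This proves \eqref{eq:potential}. \qed

\subsection{Proof of Proposition~\ref{prop:forcing}}

Let $(\chi_i)_{i\ge1}$ be a locally finite smooth partition of unity
with compact supports. Since $\sigma>0$, we can choose $a_i>0$ so
small that $\lambda_0=\sum a_i\chi_i$ satisfies
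\[
 u^m|\nabla\lambda_0|\le\frac\sigma4,\qquad
 \lambda_0u^m\le
 \min\Bigl\{\frac1\rho,\Bigl(\frac{\sigma}{4C_*}\Bigr)^{1/2}\Bigr\},
 \qquad\int_M\lambda_0u^mw\le1.
\]
It suffices to make the $i$th summand satisfy these bounds with an
additional factor $2^{-i}$.

Put $\eta=N/\min_Qu^m$. Let $R=R_i$ be a good radius with
$Q\subset B_R(p)$. Choose a smooth function $0\le\zeta\le1$ that
equals one on $B_R(p)$, is supported in $B_{2R}(p)$, and satisfies
$|\nabla\zeta|\le2/R$. On $\supp\nabla\zeta$, Lemma~\ref{lem:good}
and \eqref{eq:weight} give $\sigma\ge cR^{-2-2\varepsilon}$. Hence,
by \eqref{eq:parameters},
\[
 \frac{\eta u^m|\nabla\zeta|}{\sigma}
 \le C\eta\,\Phi(R)^mR^{1+2\varepsilon}
 =C\eta\bigl(R^\delta\Phi(R)\bigr)^m.
\]
This is at most $1/4$ for large $i$. The function
$h=(\lambda_0+\eta\zeta)u^m$ is then admissible, and $h\ge N$ on $Q$.
\qed

\section{Proofs of Section~\ref{sec:cuts}}\label{app:cuts}

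\subsection{Proof of Lemma~\ref{lem:area}}

Each point of $B_{R/4}(z)$ is joined to a nearest point of $Z$ by a
normal geodesic of length less than $R/4$. That nearest point lies in
$B_{R/2}(z)$, where $|H_g|\le2\Lambda/R$. By the Heintze--Karcher
inequality \cite{HK}, the Jacobian of the normal exponential map at
distance $t$ along such a geodesic is at most $(1+|H_g|t/3)^3$. Thus
\[
 \Vol B_{R/4}(z)\le C(\Lambda)\,R\,
 \Area_g\bigl(Z\cap B_{R/2}(z)\bigr).
\]
Also $V(R)\le\Vol B_{2R}(z)\le8^4\Vol B_{R/4}(z)$. \qed

\subsection{Proof of Proposition~\ref{prop:barrier}}

Let $A$ be a compact regular domain containing the given set in its
interior. Add a nonnegative compactly supported smooth function to
$2h$ to obtain $h_+\ge2h$ with $H_w(Y_A)<h_+$. Write $\Per_w$ for
perimeter weighted by $w$, and put
\[
 C_0=\Per_w(A)+\int_Mh_+w.
\]
This is finite by \ref{F3}. By \ref{F2} and \eqref{eq:weight}, there
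is $\Lambda$ with $h_++1/\rho+|\nabla f|\le\Lambda/\rho$ on $M$.
Lemma~\ref{lem:area}, \eqref{eq:potential}, and \eqref{eq:areagrowth}
give a radius $R_*$, with $A\subset B_{R_*}(p)$, that has the
following property:
\begin{equation}\label{eq:Rstar}
 |H_g|\le\Lambda/\rho\ \text{ on }Z,\quad\int_Zw\le C_0
 \quad\Longrightarrow\quad Z\subset B_{R_*}(p).
\end{equation}
Here $Z$ is any smooth hypersurface that is closed as a subset.

Now choose a smooth function $\kappa$ such that $0\le\kappa\le1/\rho$,
$\kappa=0$ on $B_{R_*}(p)$, and $\kappa\ge1/(2\rho)$ outside a
compact set. Minimize
\[
 \cF(E)=\Per_w(E)+\int_E\kappa w-\int_Eh_+w
\]
over all sets $E\supset A$ of locally finite perimeter. A minimizing
sequence has bounded weighted perimeter, so a subsequence converges
in $L^1_{\mathrm{loc}}$. The limit $E$ is a minimizer, by lower
semicontinuity of perimeter, Fatou's lemma, and dominated
convergence. Comparison with $A$ gives
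\begin{equation}\label{eq:C0}
 \Per_w(E)+\int_E\kappa w\le C_0.
\end{equation}

The constraint is inactive. To see this, let $A_t$ be a thin outer
parallel domain of $A$, and let $X$ be the unit normal field of the
parallel hypersurfaces. For small $t$, we have $\dv(wX)<h_+w$ and
$\kappa=0$ on $A_t\setminus A$. The divergence theorem gives
\[
 \cF(E\cup A_t)-\cF(E)\le\int_{A_t\setminus E}\bigl(\dv(wX)-h_+w\bigr),
\]
so $A_t\setminus E$ has measure zero. Interior regularity for
minimizers in dimension four, as in \cite[Proposition~12]{CL}, shows
that the closed representative of $E$ is a smooth domain with
$H_w(\partial E)=h_+-\kappa$.

By \eqref{eq:Rstar} and \eqref{eq:C0}, $\partial E\subset B_{R_*}(p)$.
Since $M$ has one end, either $E$ or its complement is bounded.
By \eqref{eq:areagrowth}, $\int_{B_R(p)}w/\rho\ge cR^{3-2\gamma}$, so
$\kappa w$ has infinite integral over the complement of any compact
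set. Thus \eqref{eq:C0} forces $E$ to be bounded. On its boundary,
$\kappa=0$ and $H_w=h_+>h$. Take $B=E$. \qed

\subsection{Proof of Proposition~\ref{prop:stability}}

Write $H=H_g=h-f_\nu$ and $J=|\mathrm{II}|^2+\Ric_g(\nu,\nu)$.
The linearization of $H_w-h$ for normal speed $\phi$ is
\[
 -\Delta_Z\phi-\langle\nabla^Zf,\nabla^Z\phi\rangle
 -\bigl(J-\Hess f(\nu,\nu)+h_\nu\bigr)\phi.
\]
This operator is self-adjoint for $w\,dA$. Stability therefore means
\[
 \int_Zw|\nabla^Z\phi|^2\ge
 \int_Zw\bigl(J-\Hess f(\nu,\nu)+h_\nu\bigr)\phi^2.
\]
Substitute $\phi=w^{-1/2}\psi$ and
$\Hess f(\nu,\nu)=\Delta f-\Delta_Zf-Hf_\nu$, and integrate the term
$\psi^2\Delta_Zf$ by parts. This gives
\[
 \int_Z\bigl|\nabla^Z\psi+\tfrac12\psi\nabla^Zf\bigr|^2
 \ge\int_Z\bigl(J+Hf_\nu-\Delta f+h_\nu\bigr)\psi^2.
\]
Since $h=\lambda e^{\beta f}$, condition \ref{F1} gives
$h_\nu\ge\beta hf_\nu-\sigma/2$. Using \eqref{eq:weight}, we obtain
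\begin{multline}\label{eq:master}
 \int_Z\Bigl(\bigl|\nabla^Z\psi+\tfrac12\psi\nabla^Zf\bigr|^2
 -\frac{|\nabla^Zf|^2}{\gamma}\psi^2\Bigr)\\
 \ge\int_Z\Bigl(J+Hf_\nu+\beta hf_\nu+\frac{f_\nu^2}\gamma
 +\frac\sigma2\Bigr)\psi^2.
\end{multline}

\emph{Proof of \eqref{eq:psc}.}
Because $\gamma\le2$, the integrand on the left of \eqref{eq:master}
is at most $2|\nabla^Z\psi|^2$. Nonnegative Ricci curvature implies
$\Scal_g\ge\Ric_g(\nu,\nu)$, so the Gauss equation gives
\[
 \Scal_Z=\Scal_g-2\Ric_g(\nu,\nu)+H^2-|\mathrm{II}|^2\ge H^2-J.
\]
Thus $J\ge H^2-\Scal_Z$. Moreover, $\beta-1=2/\sqrt\gamma$, so
\[
 H^2+Hf_\nu+\beta hf_\nu+\frac{f_\nu^2}\gamma
 =h^2+(\beta-1)hf_\nu+\frac{f_\nu^2}\gamma
 =\Bigl(h+\frac{f_\nu}{\sqrt\gamma}\Bigr)^2\ge0.
\]
This proves \eqref{eq:psc}. It follows that the conformal Laplacian
$-8\Delta_Z+\Scal_Z$ has positive first eigenvalue. If $\psi_1>0$ is
a first eigenfunction, then $\psi_1^4g|_Z$ has positive scalar
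curvature.

\emph{Proof of \eqref{eq:confine}.}
Take $\psi=u^{-m/2}=e^{-\beta f/2}$. Since $(\beta-1)^2/4=1/\gamma$,
the left side of \eqref{eq:master} vanishes. On the right we use
$J\ge H^2/3$ and
\[
 \frac{H^2}3+Hf_\nu+\beta hf_\nu+\frac{f_\nu^2}\gamma
 =\Bigl(\frac1\gamma-\frac23\Bigr)f_\nu^2
  +\Bigl(\beta+\frac13\Bigr)hf_\nu+\frac{h^2}3\ge-C_*h^2.
\]
This proves \eqref{eq:confine}. \qed

\subsection{Proof of Theorem~\ref{thm:cuts}}

Let $A$ be a compact regular domain containing the given set in its
interior. By Proposition~\ref{prop:forcing}, choose an admissible $h$
with $H_w(Y_A)<h$. Put $k=w^{-1/3}h$. By \eqref{eq:conformal},
comparing $H_q$ with $k$ is the same as comparing $H_w$ with $h$.
Proposition~\ref{prop:barrier} gives \ref{O3}.

Fix a compact regular domain $D\supset A$ such that the inequalities
in \ref{F2} hold outside $\intt D$. Call a compact regular domain $B$
a \emph{barrier} if $D\subset\intt B$ and $H_q(Y_B)>k$. Let $T_B$ be
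the domain that Theorem~\ref{input:eichmair} gives for $A$, $B$,
and $k$.

Every component $Z$ of $Y_{T_B}$ is stable. Otherwise, a small outward
displacement of $Z$ by a positive first eigenfunction would have
$H_w<h$, contradicting property~(1) of $T_B$. Hence $Y_{T_B}$ admits
PSC by Proposition~\ref{prop:stability}.

We claim that all the domains $T_B$ lie in one compact set. Apply
property~(2) to $T_B\cup D$, approximated by smooth domains. This
gives
\[
 \Area_q(Y_{T_B}\cap\intt D)\le\Area_q(Y_D).
\]
Outside $\intt D$, the integrand in \eqref{eq:confine} is at least
$u^{-m}\sigma/2>0$. Hence each component $Z$ meets $D$, and
\begin{equation}\label{eq:C2}
 \int_{Z\setminus D}u^{-m}\sigma\le C_1
\end{equation}
with $C_1$ independent of $B$ and $Z$.

Let $R=R_i\ge1$ be a good radius with $D\subset B_{R/2}(p)$. Suppose
that $Z\not\subset B_R(p)$. Since $Z$ is connected and meets $D$, it
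contains a point $z$ with $d_g(p,z)=R$. The ball $B_{R/2}(z)$ misses
$D$. On $Z$ we have $|H_g|\le h+|\nabla f|\le C/\rho$, with $C$
independent of $B$. Lemma~\ref{lem:area}, \eqref{eq:potential},
\eqref{eq:weight}, and \eqref{eq:C2} now give
\[
 C_1\ge c\,\Phi(R)^{-m}\,
 \frac{1}{R^{2\varepsilon}V(R)\Phi(R)}\,\frac{V(R)}R
 =\frac{c}{\bigl(R^\delta\Phi(R)\bigr)^m\,\Phi(R)}.
\]
The right side tends to infinity with $i$. Thus there is a fixed $R$
with $Y_{T_B}\subset B_R(p)$ for every barrier $B$. As $M$ has one
end, there is a compact set $Q_*\supset B_R(p)$ whose complement is
connected and unbounded. This complement misses $Y_{T_B}$ and is not
contained in the compact set $T_B$. Hence $T_B\subset Q_*$, which
proves the claim.

Choose a barrier $B_0$ with $Q_*\subset\intt B_0$, and set
$K=T_{B_0}$. Then \ref{O1} holds. Let $L\supset K$ be a compact
regular domain with $H_q(Y_L)\le k$, and choose a barrier $B$ with
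$L\subset\intt B$. Property~(1) gives
$L\subset T_B\subset Q_*\subset\intt B_0$. Property~(1) for $B_0$
then gives $L\subset K$. This proves \ref{O2}. \qed

\section{Proofs of Section~\ref{sec:handles}}\label{app:handles}

\subsection{Proof of Proposition~\ref{prop:band}}

All geometric quantities in this proof refer to $q$. Steps~1--3 are
adapted from \cite[Appendix~C]{AY}. Let $k$ be as in
Definition~\ref{def:cut}, and fix $B$ as in \ref{O3} with
$K'\subset\intt B$.

Choose smooth defining functions with $K=\{s\le0\}$ and
$K'=\{s'\le0\}$ that equal the signed distances near the two
boundaries. Both boundaries have positive mean curvature. By
\ref{T2}, there are $L,\tau>0$ with the following properties. The
sets $\{|s|\le\tau\}$ and $\{|s'|\le\tau\}$ are disjoint collars on
which $s$ and $s'$ are the signed distances. The functions $e^{Ls}$
and $e^{Ls'}$ are three-convex on the respective collars.
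Put $\Gamma=\{s\le-\tau\}$, and define
\[
 \cU=\{v\in C^\infty(K'):\ v<0\text{ on }\Gamma,\
 v\text{ is three-convex on }\{v\ge0\}\}.
\]
This class contains the negative constants and
$v_0=e^{Ls'}-e^{-L\tau/2}$, and it is closed under positive scaling.
By compactness, each $v\in\cU$ is three-convex on $\{v\ge-2a\}$ for
small $a>0$. Hence \ref{T3} shows that $\rmax_a(v_1,v_2)\in\cU$ for
$v_1,v_2\in\cU$ and small $a$. Define the hull
\[
 S=\{x\in K':v(x)\le0\text{ for all }v\in\cU\}.
\]
It is compact, and $v_0$ shows that $\Gamma\subset S\subset\intt K'$.
Taking finitely many rounded maxima, we see that
\begin{equation}\label{eq:separate}
 \text{every compact }Q\subset K'\setminus S\text{ admits }
 v\in\cU\text{ with }v>0\text{ on }Q.
\end{equation}

\medskip
\emph{Step 1. No smooth function that is three-convex at
$x\in S\setminus\Gamma$ has a local maximum on $S$ at $x$.}

Suppose that $\phi$ is such a function. Subtract a small multiple of
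$d(x,\cdot)^2$ and add a constant. We may then assume that $\phi$ is
three-convex on a closed ball $\Omega\subset\intt K'\setminus\Gamma$
centered at $x$, that $\phi(x)>0$, and that $\phi<-2b$ on
$S\cap\partial\Omega$ for some $b>0$. The compact set
$Q=\partial\Omega\cap\{\phi\ge-2b\}$ misses $S$. Use
\eqref{eq:separate}, scale, and take a rounded maximum with $-b$.
This gives $v\in\cU$ with $v>\phi$ on $Q$ and $v\ge-b$ everywhere.
In particular, $v>\phi$ on $\partial\Omega$. For small $a$, the
function equal to $\rmax_a(v,\phi)$ on $\Omega$ and to $v$ elsewhere
is smooth and belongs to $\cU$. It is positive at $x$, contrary to
$x\in S$.

\medskip
\emph{Step 2. A uniform distance from mean-convex boundaries.}

Let $k_0=\min_Bk>0$, choose $\Lambda>0$ with $\Ric\ge-\Lambda q$ on
$B$, and put $l_0=\min\{\tau,k_0/\Lambda\}$. We claim that
\begin{equation}\label{eq:protect}
 K\cup S\subset E\subset B,\quad H_q(Y_E)\ge k_0
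 \quad\Longrightarrow\quad d(S,Y_E)\ge l_0
\end{equation}
for every compact regular domain $E$.

Suppose that $l=d(S,Y_E)<l_0$ is attained at $x\in S$ and $y\in Y_E$.
Since $d(\Gamma,Y_E)\ge\tau$, we have $x\notin\Gamma$. If $l=0$, apply
\ref{T2} to a defining function of $E$. The resulting function has a
maximum on $S$ at $x$, which contradicts Step~1.

If $l>0$, a minimizing geodesic from $y$ to $x$ lies in $E$ and is
normal to $Y_E$. Choose a small hypersurface $\Sigma$ outside
$\intt E$, tangent to $Y_E$ at $y$, whose second fundamental form at
$y$ is strictly smaller than that of $Y_E$. Since $k_0>\Lambda l$, we
can require $H_q(\Sigma)(y)>\Lambda l$. The index form of the geodesic
relative to $Y_E$ is nonnegative, and the index form relative to
$\Sigma$ is therefore positive definite. Thus $\Sigma$ has no focal
point along the geodesic, including at $x$.

The inward normal exponential map of $\Sigma$ now defines a smooth
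distance coordinate $\ell$ near the geodesic, with $\ell(x)=l$. A
normal geodesic from $\Sigma$ to a point near $x$ must meet $Y_E$.
Hence $\ell\ge d(\cdot,Y_E)\ge l$ on $S$ near $x$. The Riccati
inequality gives
\[
 \Delta\ell(x)\le-H_q(\Sigma)(y)+\Lambda l<0.
\]
Since $\Hess\ell(\nabla\ell,\cdot)=0$, fact \ref{T2} shows that
$e^{-L'\ell}$ is three-convex at $x$ for large $L'$. This function has
a local maximum on $S$ at $x$, again contradicting Step~1.

\medskip
\emph{Step 3. The hull lies in $\intt K$.}

Choose $0<l_1<\min\{l_0,d(K',Y_B)\}$, and let $N$ be the open
$l_1$-neighborhood of $S$. Take a smooth function $\chi\ge0$ that is
compactly supported in $N$ and equals one on $S$. Let
$t>\max\{0,\max_Ss\}$ be a regular value of $s/\chi$ on $\{\chi>0\}$,
and put $D=\{s-t\chi\le0\}$. Since $d\chi=0$ wherever $\chi=0$, zero
is a regular value of $s-t\chi$. Thus $D$ is a compact regular domain
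with $K\cup S\subset D\subset\intt B$, and it agrees with $K$ outside
$\supp\chi$.

Choose a smooth function $\xi\ge0$, compactly supported in $N$, that
is so large on $\supp\chi$ that $H_q(Y_D)\le k+\xi$. We still have
$H_q(Y_B)>k+\xi$. Theorem~\ref{input:eichmair} gives a compact regular
domain $E$ with $D\subset E\subset\intt B$ and $H_q(Y_E)=k+\xi\ge k_0$.
By \eqref{eq:protect}, $Y_E$ misses $N$, so $H_q(Y_E)=k$. Property
\ref{O2} forces $E=K$. Hence $S\subset K$, and $S$ misses $Y_K$.

\medskip
\emph{Step 4. A Morse function on the band.}

By Step~3 and \eqref{eq:separate}, some $v\in\cU$ satisfies $v>3$ on
$K'\setminus\intt K$. Fix $0<a<e^{-L\tau}$. On
$W_0=K'\setminus\intt\Gamma$, define
\[
 F_1=\begin{cases}
  \rmax_a(e^{Ls},v)&\text{on }\{-\tau\le s\le0\},\\
  v&\text{on }K'\setminus K.
 \end{cases}
\]
The two formulas agree near $Y_K$. Wherever $v$ contributes to the
rounded maximum, it is positive and hence three-convex. Thus $F_1$
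is three-convex on $W_0$. It equals $e^{Ls}$ near $Y_\Gamma$, and it
is greater than $e^{-L\tau}$ away from $Y_\Gamma$.

Choose $\mu>0$ with $\mu v_0|_{Y_{K'}}>\max F_1+2a$, and put
$F=\rmax_a(F_1,\mu v_0)$. Wherever $\mu v_0$ contributes, it is
positive, so $F$ is three-convex. It equals $e^{Ls}$ near $Y_\Gamma$
and $\mu v_0$ near $Y_{K'}$. Its minimum and maximum are attained
exactly on these two boundaries, which are regular levels.

A $C^2$-small perturbation, fixed near the boundary, makes $F$ a Morse
function with the same properties. By \ref{T1}, its indices are at
most two. Morse theory \cite[Section~3]{Milnor} gives
$\Gamma\prec K'$. Since $K\setminus\intt\Gamma$ is a collar of
$Y_\Gamma$ in the interior of $K'$, we conclude that $K\prec K'$. \qed

\section{Proofs of Section~\ref{sec:topology}}\label{app:topology}

\subsection{Proof of Lemma~\ref{lem:normal}}

We first make the domains connected. After passing to a subsequence,
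we may assume that $K_j$ lies in one component of $K_{j+1}$. Arrange
the handles between them in increasing order of index. Form the graph
whose vertices are the components of $K_j$ and the $0$-handles, and
whose edges are the $1$-handles. All components of $K_j$ lie in one
component of this graph, so some tree contains them all.

Attach the handles of this tree to $K_j$. This gives a connected
domain $K_j^\#$ with $K_j\prec K_j^\#\prec K_{j+1}$. Its boundary is
obtained from $Y_{K_j}$ and some three-spheres by surgeries on
$0$-spheres, and hence it admits PSC \cite{GL}. Replace $K_j$ by
$K_j^\#$. Each $\pi_1(K_j)$ is finitely generated and $M$ is simply
connected. After passing to a further subsequence, all the maps
$\pi_1(K_j)\to\pi_1(K_{j+1})$ are therefore trivial.

Let $K=K_j$. For $i>j$, the pair $(K_i,K)$ has relative cells of
dimension at most two. Taking the direct limit, we find that
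$H_3(M,K)=H_4(M,K)=0$ and that $H_2(M,K)$ is torsion-free. Since $M$
is contractible, $H_2(K)=H_3(K)=0$, and $H_1(K)\cong H_2(M,K)$ is free
abelian of finite rank. Duality and the universal coefficient theorem
give
\[
 H_1(K,Y_K)\cong H^3(K)=0,\qquad H_2(K,Y_K)\cong H^2(K)=0.
\]
Thus $Y_K$ is connected and $H_1(Y_K)\to H_1(K)$ is an isomorphism.

A closed oriented 3-manifold admitting PSC is a connected sum of
spherical space forms and copies of $S^1\times S^2$
\cite[Proposition~2.2]{CMM}. Since $H_1(Y_K)$ is torsion-free, each
spherical summand is a homology sphere. It is therefore $S^3$ or
$\pm P$; see \cite[Corollary~2.3]{CMM}. \qed

\subsection{Proof of Proposition~\ref{prop:free}}

Write $K=K_j$ and $K'=K_{j+1}$, and let $b$ be the rank of $H_1(K)$.
Suppose that $Y_K=P'\mathbin{\#}Y_1$ with $P'=\pm P$.

\medskip
\emph{The relators.}
Both domains are connected, so the $0$-handles between them can be
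cancelled. Thus $K'$ is obtained from $K$ by attaching $n$ one-handles
and $l$ two-handles. With $F_n$ the free group of rank $n$,
\[
 \pi_1(K')=\bigl(\pi_1(K)*F_n\bigr)/
 \langle\!\langle\omega_1,\dots,\omega_l\rangle\!\rangle.
\]
Since $H_2(K')=0$, the sequence
\[
 0\longrightarrow\Z^l\longrightarrow H_1(K)\oplus\Z^n
 \longrightarrow H_1(K')\longrightarrow0
\]
is exact. Its first map sends the standard basis to the classes of
the $\omega_i$, and its last group is free. We can therefore choose
further elements $\omega_{l+1},\dots,\omega_{b+n}$ of $\pi_1(K)*F_n$
such that the classes of all the $\omega_i$ form a basis of
$H_1(K)\oplus\Z^n$.

\medskip
\emph{The partial double.}
Attach an abstract three-handle to $K$ along the connected-sum sphere.
The resulting manifold $K^+$ has boundary $P'\sqcup Y_1$, and
\[
 \pi_1(K^+)=\pi_1(K),\qquad \chi(K^+)=\chi(K)-1=-b.
\]
Since $H_1(P')=0$, the map $H_1(Y_1)\to H_1(K^+)$ is an isomorphism.
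Put
\[
 X_0=\bigl(K^+\cup_{Y_1}(-K^+)\bigr)\mathbin{\#}n(S^1\times S^3),
\]
where the connected sums are taken in the interior. Then
$\partial X_0=P'\sqcup-P'$ and $\chi(X_0)=-2b-2n$. The first copy of
$K^+$ and the $n$ circle factors give a homomorphism
\[
 \iota:\pi_1(K)*F_n\longrightarrow\pi_1(X_0).
\]
By the Mayer--Vietoris sequence, $\iota$ induces an isomorphism on
first homology.

\medskip
\emph{The surgeries.}
Represent $\iota(\omega_1),\dots,\iota(\omega_{b+n})$ by disjoint
embedded circles in the interior of $X_0$. Their normal bundles are
trivial because $X_0$ is oriented. Perform surgery on all of them,
with any framings, and call the result $X$. Each surgery kills the
class of its circle in $\pi_1$ and raises the Euler characteristic
by two. Hence
\[
 \partial X=P'\sqcup-P',\qquad H_1(X)=0,\qquad\chi(X)=0.
\]
Let $\partial_\pm$ be the two boundary components. We have
$H_0(X,\partial_\pm)=H_1(X,\partial_\pm)=0$. Duality gives
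$H_i(X,\partial_\pm)\cong H^{4-i}(X,\partial_\mp)$. It follows that
these groups vanish for $i=3,4$ and are free for $i=2$. The rank for
$i=2$ is $\chi(X)-\chi(\partial_\pm)=0$. Thus $X$ is an integral
homology cobordism.

The composite $\pi_1(K)*F_n\to\pi_1(X_0)\to\pi_1(X)$ kills
$\omega_1,\dots,\omega_l$, so it factors through $\pi_1(K')$. Its
restriction to $\pi_1(K)$ is therefore trivial. The boundary component
$P'$ of the first copy of $K^+$ maps to $\pi_1(X)$ through $\pi_1(K)$,
so its fundamental group has trivial image. This contradicts
Theorem~\ref{input:daemi}. \qed

\end{document}
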